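\documentclass{llncs}

\usepackage{amsmath,amssymb,amsfonts}

\newcommand{\nsn}{{\sf Node-Weighted SN}}
\newcommand{\hsn}{{\sf Hypergraph SN}}
\newcommand{\EE}{{\cal E}}
\newcommand{\FF}{{\cal F}}
\newcommand{\CC}{{\cal C}}
\newcommand{\DD}{{\cal D}}
\newcommand{\GG}{{\cal G}}
\newcommand{\df}{\mathrm{def}}
\newcommand{\opt}{{\sf opt}}

\begin{document}

\title{Approximating Node-Weighted and \\ Hypergraph Survivable Network Problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\institute{}

\maketitle

\begin{abstract}
In the {\sf Node-Weighted Survivable Network} problem we are given an undirected graph with costs
on nodes and edges, and we seek a cheapest subgraph that has $r_{uv} \leq k$ disjoint paths
between every two terminals $u,v$. For $k=1$ the approximability is $\Theta(\ln n)$, by a result
of Klein and Ravi. For element-connectivity, where the paths may share terminals only, the best
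known ratio for general $k$ was $O(k \ln n)$, due to Nutov. We show that no dependence on $k$
is needed. We give a randomized algorithm with ratio $O(\ln n)$ for arbitrary requirements,
which is optimal up to a constant factor. The same ratio holds for {\sf Survivable Network}
in hypergraphs, relative to the cut LP.
For the node-connectivity version we improve the ratio from $O(k^4\ln^2 n)$ to $O(k^3 \ln^2 n)$.
For the edge-connectivity version we improve it from $O(k \ln n)$ to $O(k)$ whenever $k$ exceeds
a fixed power of $\ln n$.

Our starting point is the method of Kortsarz and Nutov for instances in which the edges for sale
form a star. We add a fictitious star to the instance. It lets us work on many augmentation steps
at the same time, and pay the logarithmic price of set cover once for all of them.
\end{abstract}

\section{Introduction}

In {\sf Survivable Network} ({\sf SN}) problems one looks for a cheap subgraph with a prescribed
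number of disjoint paths between given pairs of nodes. We study the version in which nodes have
costs as well as edges. All graphs are undirected.

\begin{definition}
Given positive integer node capacities $q$, let $\lambda^q_G(u,v)$ be the largest size of a
collection of edge-disjoint $uv$-paths in $G$ that passes through every node $w \neq u,v$
at most $q_w$ times.
\end{definition}

\begin{center}
\fbox{
\begin{minipage}{0.960\textwidth}
\noindent
{\nsn} \\
{\em Instance:}
A graph $G=(V,E)$ with non-negative costs $c$ on $V \cup E$, node capacities $q$,
and integer requirements $\{r_{uv}:u,v \in V\}$. \\
{\em Objective:}
Minimize the total cost of the nodes and the edges of a subgraph $G'$ that has
$\lambda^q_{G'}(u,v) \geq r_{uv}$ for all pairs with $r_{uv}>0$.
\end{minipage}
}
\end{center}

Let $n=|V|$ and $k=\max r_{uv}$. We may assume that all capacities are at most $k$.
A {\em terminal} is a node that takes part in a positive requirement.
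Every solution contains the terminals, so we assume that they have cost zero.
Three choices of the capacities have been studied extensively.
\begin{enumerate}
\item {\em Edge-connectivity}: every node has capacity $k$.
\item {\em Element-connectivity}: terminals have capacity $k$, and the other nodes have capacity $1$.
\item {\em Node-connectivity}: every node has capacity $1$.
\end{enumerate}

When only edges have costs, the first two versions admit ratio $2$ for every $k$ \cite{Jain,FJW}.
With node costs, the case $k=1$ is {\sf Node-Weighted Steiner Forest}, which admits ratio
$O(\ln n)$ and is as hard to approximate as {\sf Set-Cover} \cite{KR}.
For general $k$, Nutov obtained ratio $O(k \ln n)$, first for edge-connectivity \cite{N-nw}
and then for element-connectivity \cite{N-bi}; see also \cite{Vak}.
In minor-closed families, ratio $O(k)$ was obtained in \cite{CEV}.
These algorithms raise the connectivity in $k$ steps and pay for each step separately.

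For edge-connectivity a polylogarithmic ratio is unlikely, as it would give such a ratio for
{\sf Densest $k$-Subgraph} \cite{N-nw}. That reduction relies on costly nodes that carry many paths,
so it does not apply to element-connectivity as defined above. To the best of our knowledge,
it has remained open whether the ratio of Klein and Ravi extends to all $k$ for this version,
as the ratio $2$ does for edge costs. We show that it does. Table~\ref{tbl} compares the ratios.

\begin{table}[htbp]
\begin{center}
\begin{tabular}{|l||l|l|} \hline
{\em Problem}        & {\em Previous}                         & {\em This paper} \\ \hline \hline
Element-connectivity & $O(k \ln n)$ \cite{N-bi,Vak}           & $O(\ln n)$, tight \\ \hline
Edge-connectivity    & $O(k \ln n)$ \cite{N-nw}               & $O(k)+(\ln n)^{O(1)}$ \\ \hline
Node-connectivity    & $O(k^4 \ln^2 n)$ \cite{N-bi,Vak}       & $O(k^3 \ln^2 n)$ \\ \hline \hline
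{\hsn}               & $O(k \ln n)$ \cite{N-bi,CR}            & $O(\ln n)$, tight \\
                     & $O(\Delta)$, see \cite{CR}             & $O(\ln (2\Delta) \ln (2k))$ \\ \hline
\end{tabular}
\end{center}
\caption{Ratios for the three versions of {\nsn} and for {\hsn}.
Here $\Delta$ is the largest size of a hyperedge of positive cost.}
\label{tbl}
\vspace*{-0.6cm}
\end{table}

Our algorithms are randomized. They always return a feasible solution and run in expected
polynomial time, and the ratios refer to the expected cost. We do not optimize constants.
Let $q^*$ be the largest capacity of a node of positive cost ($q^*=1$ if there is no such node).

\begin{theorem} \label{t:node}
{\nsn} in which every terminal has capacity $k$ admits ratio $O(q^* \ln n)$,
and also ratio $O(k)+(\ln n)^{O(1)}$.
\end{theorem}

\begin{corollary} \label{c:node}
{\nsn} admits ratio $O(\ln n)$ for element-con\-nec\-tivity,
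$O(k)+(\ln n)^{O(1)}$ for edge-connectivity, and $O(k^3 \ln^2 n)$ for node-connectivity.
\end{corollary}

We derive Theorem~\ref{t:node} from an algorithm for a problem of Zhao, Nagamochi, and Ibaraki
\cite{ZNI}. A node set $e$, such as an edge or a hyperedge, {\em covers} a set $X$ if $e$ has a node
in $X$ and a node outside $X$. For a collection $J$ of edges or hyperedges, $\delta_J(X)$
consists of the members of $J$ that cover $X$, and $d_J(X)=|\delta_J(X)|$.

\begin{center}
\fbox{
\begin{minipage}{0.960\textwidth}
\noindent
{\hsn} \\
{\em Instance:}
A hypergraph $(V,\EE)$ with non-negative costs $\{c_h:h \in \EE\}$,
and integer requirements $\{r_{uv}:u,v \in V\}$. \\
{\em Objective:}
Find a cheapest $H \subseteq \EE$ such that $d_H(X) \geq f(X)$ for all $X \subseteq V$, where
$f(X)=\max\{r_{uv}:u \in X,v \in V \setminus X\}$ and $f(\emptyset)=f(V)=0$.
\end{minipage}
}
\end{center}

By Menger's Theorem, this asks for $r_{uv}$ hyperedge-disjoint $uv$-paths for every pair.
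Parallel hyperedges are allowed, but each hyperedge can be bought only once.
The {\em cut LP} of the problem, which is solvable in polynomial time, is
$$
\min\Big\{\sum_{h \in \EE} c_hx_h \ : \ x(\delta_\EE(X)) \geq f(X) \ \ \forall X \subseteq V,
\ \ 0 \leq x \leq 1\Big\} \ .
$$

\begin{theorem} \label{t:hyp}
{\hsn} admits ratio $O(\min\{\ln n,\ln(2\Delta)\ln(2k)\})$ relative to the optimal value of the cut LP.
\end{theorem}

The ratio $O(\ln n)$ is tight already for $k=1$. Given a {\sf Set-Cover} instance, add a common
root to all the sets, and require one path from the root to every element. This gives an equivalent
instance of {\hsn}, and its incidence graph gives an equivalent instance of element-connectivity
{\nsn}. Hence both problems are NP-hard to approximate within some constant multiple of $\ln n$ \cite{DS}.

Factors that depend on $k$ were recently removed also for {\sf $k$-Connected Subgraph} with edge
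costs \cite{kCS} and for {\sf Min-Power Edge Multicover} \cite{BN}. Those problems admit constant
ratios, and we do not use these results.

\section{Relations between {\sf SN} problems in graphs and in hypergraphs} \label{s:rel}

We pass between graphs and hypergraphs in both directions.
Reductions of this kind are known; see Chekuri and Rukkanchanunt \cite{CR}.

\begin{lemma} \label{l:red}
An instance of {\nsn} whose terminals have capacity $k$ reduces to an instance of {\hsn}
on at most $n^2$ nodes, with a loss of a factor $q^*$ in the ratio.
\end{lemma}
\begin{proof}
Keep the terminals. For every non-terminal $v$ and every neighbor $w$ of $v$ create a node $(v,w)$.
If $v$ is a terminal, let $(v,w)$ stand for $v$ itself.
An edge $vw$ becomes the hyperedge $\{(v,w),(w,v)\}$, of the same cost.
A non-terminal $v$ becomes $q_v$ {\em copies} of the hyperedge $\{(v,w):vw \in E\}$, each of cost $c_v$.

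Given a feasible subgraph, take its edges and all the copies of its non-terminals.
This solution is feasible, and is at most $q^*$ times as expensive.
Conversely, given a feasible $H$, take the terminals, the non-terminals that have a copy in $H$,
and the edges of $H$ between these nodes. If a simple path between terminals in $H$ visits $(v,w)$
for a non-terminal $v$, then it uses a copy of $v$. So hyperedge-disjoint paths in $H$ yield
edge-disjoint paths in this subgraph that obey the capacities.
\qed
\end{proof}

Now fix an instance of {\hsn}, and let $L=\max\{3,\lceil \ln n \rceil\}$.
Throughout, $H$ is the set of hyperedges {\em bought} so far, $x$ is a feasible solution of the cut LP,
and $\tau>0$ is an upper bound on $\sum_{h \notin H} c_hx_h$.
(If this sum is zero, we buy the support of $x$ and stop.) The set $H$ only grows.

We describe tentative solutions by ordinary edges. For every $h \in \EE$ and $v \in h$ create a
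{\em port} $v_h$. Let $P_h=\{v_h:v \in h\}$ and $P=\{P_h:h \in \EE\}$, and let $U$ consist of $V$
and all the ports. Add one more node $s \notin U$. There are two types of edges.
\begin{itemize}
\item
The {\em links} of $h$ are the edges $vv_h$ for $v \in h$. Each of them has cost $c_h$.
For $S \subseteq \EE$, the set of all links of the hyperedges in $S$ is denoted by $E(S)$.
\item
The {\em star edges} are the edges $sv$ for $v \in V$. We may create any number of distinct
parallel star edges. A set of star edges is called a {\em star}.
\end{itemize}

\begin{definition}
For a set $A$ of links and star edges let $\bar{A}=A \cup E(H)$, and let
$$
g_A(X)=f(X \cap V)-d_P(X)-d_{\bar{A}}(X) \ \ \ \ \mbox{for } X \subseteq U \ .
$$
The {\em deficiency} of $A$ is $\df(A)=\max_{X \subseteq U} g_A(X)$.
For $h \in \EE$ let $A_h=\{v \in h: vv_h \in \bar{A}\}$.
\end{definition}

The deficiency always refers to the current $H$. It does not increase when $A$ or $H$ grows.
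Let $\beta_h(X)$ be the contribution of $P_h$ and of the links of $h$ to $d_P(X)+d_{\bar{A}}(X)$.
If $X \cap V$ is fixed and we minimize over the positions of the ports of $h$, then
\begin{equation} \label{e:beta}
\min \beta_h(X)=1 \mbox{ if } A_h \mbox{ covers } X, \ \ \ \ \min \beta_h(X)=0 \mbox{ otherwise.}
\end{equation}
Indeed, if $X$ separates $u,v \in A_h$, then one of $uu_h$, $P_h$, $v_hv$ covers $X$,
while putting every port on the side of its node gives $\beta_h(X) \leq 1$.
In the other case we put all the ports on a side that contains $A_h$.
In particular, $\df(\emptyset)=\max_{X \subseteq V}(f(X)-d_H(X))$,
so our goal is to reach $\df(\emptyset)=0$.

Given a link set $B$, we can buy the hyperedges that own its links for at most $c(B)$.
This is a poor bound when many links belong to the same hyperedge.
The next two theorems imply Theorems \ref{t:node} and \ref{t:hyp}.
The first finds a link set that performs many augmentation steps and is too expensive by only
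a polylogarithmic factor. The second removes that factor.

\begin{theorem} \label{t:star}
Let $\df(\emptyset) \leq K$ for an integer $K \geq 1$, and let $b=\min\{\lceil K/2 \rceil,L\}$.
Suppose that $K \geq L^2$, or that $x_h \leq 1/L$ for all $h \notin H$.
Then we can buy hyperedges of expected cost $O(L\tau/K)$ and find a link set $B$
with $\df(B) \leq K-b$ and $c(B)=O(L^2 \tau/K)$.
\end{theorem}

\begin{theorem} \label{t:links}
There is a constant $\gamma \geq 1$ with the following property.
Let $\df(\emptyset) \leq K$ and $1 \leq b \leq \lceil K/2 \rceil$ for integers $K,b$.
Let $B$ be a given link set with $\df(B) \leq K-b$ and $c(B) \leq R\tau/K$, where $R \geq 2$.
Suppose that $b=1$, or that $K \geq L(2^bR)^\gamma$.
Then we can buy hyperedges of expected cost $O((b+\ln R)\tau/K)$, after which $\df(\emptyset) \leq K-b$.
\end{theorem}

Let us describe the ideas and their origin. Kortsarz and Nutov \cite{KN} treat instances in which
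the edges for sale form a star. They use two facts. First, for a star, an augmentation step amounts
to hitting the minimal tight sets. Second, the LP scaling of Goemans et al.\ \cite{GGPSTW} works for
node costs when a node supplies one unit of connectivity, so a step at deficiency $K$ has fractional
cost $\tau/K$. In our setting a step may cost $\ln n$ times its fractional cost,
and scaling alone leads to ratio $O(\ln k \ln n)$.

We would like one random sample of hyperedges to serve many steps.
The obstacle is that the tight sets of a step are defined only after the earlier steps are done.
This is where the star comes in. We complete the next $b$ steps at once with fictitious star edges,
and then remove these edges from all the steps in parallel.
Each common sample shrinks the star of a step by a constant factor, with constant probability,
and the old star is handed to the next step. The process ends after $O(b+\ln n)$ samples rather than
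$O(b \ln n)$, which gives Theorem~\ref{t:star}.
For Theorem~\ref{t:links} we run the same process on links instead of star edges.

The external node $s$ is a classical device in connectivity augmentation \cite{Frank}.
The dual growth and the witness sets below come from Williamson et al.\ \cite{WGMV}, and
measuring progress by the number of minimal tight sets comes from \cite{KR,N-nw}.
Byrka et al.\ \cite{BGRS} sample hyperedges of an LP solution to make a graph solution cheaper,
for {\sf Steiner Tree}. Additive bounds of the form $O(b+\ln n)$ are familiar from pipelined
broadcasting, see for example \cite{Hae}.

\section{Tight sets, dual growth, and layers} \label{s:tools}

Fix $H$, an edge set $A$, and an integer $\kappa \geq 1$ with $\df(A) \leq \kappa$.
An edge is {\em new} if it is not in $\bar{A}$.
Let $\FF=\{X \subseteq U:g_A(X)=\kappa\}$ be the family of {\em tight} sets.
For an edge set $J$, let $\FF^J=\{X:g_{A \cup J}(X)=\kappa\}$ consist of the tight sets that
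no new edge of $J$ covers. Thus $\FF^J=\emptyset$ if and only if $\df(A \cup J) \leq \kappa-1$.
The inclusion-minimal members of $\FF^J$ are its {\em cores}.

\begin{lemma} \label{l:uncross}
For any $X,Y \in \FF^J$, one of the pairs $(X \cap Y,X \cup Y)$ and $(X \setminus Y,Y \setminus X)$
has both sets in $\FF^J$, and has the same sum of $\beta_h$-values as $(X,Y)$ for every $h$.
A core is contained in, or disjoint from, every member of $\FF^J$.
The cores are pairwise disjoint, and each of them meets $V$.
\end{lemma}
\begin{proof}
It is well known (cf.\ \cite{Jain}) that for one of the two pairs, the sum of the values of
$f(\cdot \cap V)$ is at least the sum for $(X,Y)$.
Every edge or hyperedge covers the sets of either pair at most as many times as it covers $X$ and $Y$.
So the values of $g_{A \cup J}$ on the chosen pair sum to at least $2\kappa$.
Each value is at most $\kappa$, hence all these inequalities are equalities.
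If a core $C$ met $X$ without being contained in it, then $C \cap X$ or $C \setminus X$ would be
a smaller member. Finally, $g_A(X) \leq 0$ if $X \cap V=\emptyset$.
\qed
\end{proof}

So there are at most $n$ cores. Since every member of $\FF^J$ contains a core and none contains $s$,
we get the following form of the transversal argument of \cite{KN}.

\begin{lemma} \label{l:trans}
The least size of a star $Z$ of new edges with $\FF^{J \cup Z}=\emptyset$ equals the number of cores
of $\FF^J$. It is attained by joining $s$ to one node of $V$ in each core.
\end{lemma}

\begin{definition}
A hyperedge $h$ is {\em open} for a tight set $X$ if $h$ covers $X$ but $A_h$ does not.
The {\em mass} of a set $\DD$ of hyperedges is $x(\DD)$.
\end{definition}

A hyperedge of $H$ is never open, since it has $A_h=h$.

\begin{lemma} \label{l:open}
The hyperedges that are open for a tight set $X$ have mass at least $\kappa$.
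If $h$ is open for $X$, then $P_h$ is contained in $X$ or is disjoint from $X$,
some link of $h$ covers $X$, and every such link is new.
\end{lemma}
\begin{proof}
The set $X$ maximizes $g_A$, so every $\beta_h(X)$ attains the minimum in (\ref{e:beta}).
Hence $A_h$ covers $X$ for at most $f(X \cap V)-\kappa$ hyperedges $h$.
The first claim follows, since $x \leq 1$ and the hyperedges covering $X$ have mass at least $f(X \cap V)$.
If $h$ is open then $\beta_h(X)=0$. So all the ports of $h$ are on one side of $X$, and no link of $h$
in $\bar{A}$ covers $X$. As $h$ has a node on the other side, some link of $h$ covers $X$.
\qed
\end{proof}

\begin{definition}
Let $C$ be a core of $\FF^J$, and let $\FF^J(C)$ consist of the members of $\FF^J$
that contain $C$ and no other core. Let $h \notin H$ be a hyperedge that meets $C$.
We call $h$ {\em far} for $C$ if $h$ meets another core and $A_h$ covers no member of $\FF^J(C)$.
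Otherwise $h$ is {\em near} for $C$.
For $\DD \subseteq \EE \setminus H$, the core $C$ is {\em $\DD$-rich} if the hyperedges
of $\DD$ that are far for $C$ have mass at least $\kappa/4$.
\end{definition}

\begin{lemma} \label{l:far}
\begin{itemize}
\item[{\em (i)}]
A hyperedge $h$ is near for at most $\max\{1,|A_h|\}$ cores of $\FF^J$.
\item[{\em (ii)}]
If $\FF^J$ has $\nu$ cores, and $m$ of them have a far hyperedge in $S$,
then $\FF^{J \cup E(S)}$ has at most $\nu-m/2$ cores.
\end{itemize}
\end{lemma}
\begin{proof}
(i) We may assume that $h$ meets at least two cores. For every core $C$ for which $h$ is near,
choose a minimal $X_C \in \FF^J(C)$ that $A_h$ covers. Each of these sets meets $A_h$,
so it suffices to show that any two of them, $X$ and $Y$, are disjoint.
The set $X \cap Y$ contains no core, so it is not in $\FF^J$.
By Lemma~\ref{l:uncross}, the sets $X \setminus Y$ and $Y \setminus X$ are in $\FF^J$,
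and their $\beta_h$-values sum to $2$. Tight sets attain the minimum in (\ref{e:beta}),
so $A_h$ covers $X \setminus Y$. By minimality, $X \setminus Y=X$.

(ii) If $h \in S$ is far for $C$, then $h$ is open for every member of $\FF^J(C)$.
By Lemma~\ref{l:open}, none of these sets is in $\FF^{J \cup E(S)}$.
So every core of $\FF^{J \cup E(S)}$ contains two of the $m$ cores, or one of the other $\nu-m$ cores.
The claim follows since cores are disjoint.
\qed
\end{proof}

These objects can be computed in polynomial time. In the hypergraph formed by $P$ and $\bar{A} \cup J$,
a set that contains $u$ and avoids $v,s$ is covered at least $r_{uv}-\kappa$ times,
and $\FF^J$ consists of the sets that attain equality for some $u,v$.
So minimum cut computations give the deficiency and the cores. They also decide whether some member
of $\FF^J$ contains one given set and avoids another, which identifies the far hyperedges.

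A {\em sample of rate $\alpha$} from $\DD$ includes every $h \in \DD$ independently with probability
$\min\{1,\alpha x_h\}$. It misses a given subset of $\DD$ of mass $m$ with probability at most $e^{-\alpha m}$.

\subsection*{Dual growth}

The {\em growth process} starts at time $0$ with $J=\emptyset$, and raises a variable $y_C$ at unit rate
for every current core $C$ of $\FF^J$. The {\em load} of a new link is the sum of $y_C$ over the sets $C$
that it covers. When a new link covers a current core and its load equals its cost, it is added to $J$
as a {\em paid} link. Links are added one at a time, and the cores are updated after each addition.
At any moment we may also add new links to $J$ as {\em free} links.
By Lemma~\ref{l:open}, the process can continue as long as $\FF^J \neq \emptyset$.
The load of a link never exceeds its cost.

Let $J_t$ be the set $J$ after all additions at time $t$, let $\CC(t)$ be the family of cores of
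$\FF^{J_t}$, and let $\nu(t)=|\CC(t)|$. Every core contains a core of each earlier state, so $\nu$ is
non-increasing. Going backwards through the states, we can choose for every $C \in \CC(t)$ a {\em chain}
of cores $C(t') \in \CC(t')$, $0 \leq t' \leq t$, that grows with $t'$ and ends in $C(t)=C$.
Chains that end in distinct cores of $\CC(t)$ are disjoint. For $\DD \subseteq \EE \setminus H$ put
$$
\sigma(\DD)=\frac{1}{\kappa}\sum_{h \in \DD} x_hc_h\max\{1,|A_h|\} \ .
$$

\begin{lemma} \label{l:chain}
\begin{itemize}
\item[{\em (i)}]
A hyperedge $h$ is open for the current core of a given chain for a total time of at most $2c_h$.
\item[{\em (ii)}]
Fix $t$, and take one chain for each core of $\CC(t)$ that is not $\DD$-rich.
Summed over these chains, the time during which the open hyperedges of $\DD$ have mass at least
$\kappa/2$ is at most $8\sigma(\DD)$.
\end{itemize}
\end{lemma}
\begin{proof}
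(i) By Lemma~\ref{l:open}, each set of the chain for which $h$ is open avoids $P_h$ or contains $P_h$.
The sets of the first type are all covered by the new link $vv_h$, where $v \in h$ lies in the smallest
of them. The sets of the second type are all covered by the new link $vv_h$, where $v \in h$ lies outside
the largest of them. Each of these two links has load at most $c_h$.

(ii) A hyperedge that is open for $C(t')$ meets $C=C(t)$, so at time $t$ it is far or near for $C$.
The far ones in $\DD$ have mass below $\kappa/4$. Hence at each of the times counted, the hyperedges of
$\DD$ that are open for $C(t')$ and near for $C$ have mass above $\kappa/4$.
Integrate this mass over time and sum over the chains.
By (i) and Lemma~\ref{l:far}(i), the result is at most $2\kappa\sigma(\DD)$.
\qed
\end{proof}

Suppose that we stop the process at time $t^*$. Let $Q$ be an edge set that contains the free links
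and has $\FF^{J \cup Q}=\emptyset$. {\em Pruning against $Q$} starts with the set $J'$ of all paid links,
scans them from the last to the first, and deletes a link if $\FF^{J' \cup Q}$ stays empty without it.
Call two cores of $\CC(t)$ {\em equivalent} if no member of $\FF^{J_t \cup Q}$ contains exactly one of them.
Let $m(t) \leq \nu(t)$ be the number of equivalence classes.
The next lemma is the counting argument of \cite{WGMV}, with classes in place of cores.

\begin{lemma} \label{l:prune}
After pruning, $c(J') \leq 2\int_0^{t^*} m(t)\,dt$.
\end{lemma}
\begin{proof}
The cost of a paid link equals its load. So it suffices to prove
$\sum_{C \in \CC(t)} d_{J'}(C) \leq 2m(t)$ for every $t<t^*$.
Only the links of $I=J' \setminus J_t$ contribute, and we may assume that $I \neq \emptyset$.
Let $\GG=\FF^{J_t \cup Q}$. Every member of $\GG$ is covered by a link of $I$.
Because of the order of the scan, each $e \in I$ has a {\em witness} $X_e \in \GG$ with $\delta_I(X_e)=\{e\}$.

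Choose witnesses that minimize $\sum|X_e|$ and, subject to this, maximize $\sum |X_e|^2$.
They form a laminar family. Otherwise take $X_e,X_{e'}$ that intersect and are not nested,
and replace them by the pair from Lemma~\ref{l:uncross}. Each set of that pair is covered by $I$.
Each of $e,e'$ covers at most one of the two sets, and no other link of $I$ covers any.
So the two sets are witnesses for $e$ and $e'$, contradicting our choice.

Consider the tree of this laminar family, with root $U \cup \{s\}$, and assign each point to the smallest
set that contains it. As $e$ covers no witness but $X_e$, its ends are assigned to $X_e$ and to the parent
of $X_e$. By Lemma~\ref{l:uncross}, all the points of the cores in one class are assigned to the same tree node.
Mark these nodes; there are at most $m(t)$ of them.
The sum to be bounded is at most the total degree of the marked nodes.
Every witness contains a core, so every unmarked node other than the root has degree at least $2$.
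Therefore the total degree of the marked nodes is less than twice their number.
\qed
\end{proof}

\subsection*{Layers}

We now let $A$, $\kappa$, and $H$ vary. A {\em layering} is a sequence of edge sets $A_0,A_1,\ldots,A_b$ with
$$
\df(A_0 \cup \cdots \cup A_\ell) \leq K-\ell \ \ \ \ \mbox{for } 0 \leq \ell \leq b \ .
$$
The sets $A_1,\ldots,A_b$ are its {\em layers}.
Given non-negative edge weights $w$ and a threshold $\Theta>0$, a {\em round} does the following.

\begin{center}
\fbox{
\begin{minipage}{0.960\textwidth}
\begin{enumerate}
\item
Each layer $\ell$ with $w(A_\ell)>\Theta$ is {\em active}. It tries to find a set $A'_\ell$ with
$w(A'_\ell) \leq \frac{7}{8}w(A_\ell)$ and $\df(A_0 \cup \cdots \cup A_{\ell-1} \cup A'_\ell) \leq K-\ell$.
For this purpose $H$ and $A_0$ may be enlarged.
\item
All layers that succeed are replaced simultaneously by their sets $A'_\ell$.
The old set $A_\ell$ of such a layer is added to layer $\ell+1$, or is discarded if $\ell=b$.
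\end{enumerate}
\end{minipage}
}
\end{center}

\begin{lemma} \label{l:pipe}
A round turns a layering into a layering, and at most doubles the total weight of the layers.
Suppose that all layers start with weight at most $R\Theta$, where $R \geq 1$, and that every active layer
succeeds with probability at least $1/2$, conditioned on the earlier rounds.
Then with probability at least $1/2$, after $M=\lceil 32(5b+\ln R) \rceil$ rounds
all layers have weight at most $\Theta$.
\end{lemma}
\begin{proof}
After a round, the union of the sets with indices $0,\ldots,\ell$ contains the old sets
$A_1,\ldots,A_{\ell-1}$, the enlarged $A_0$, and one of $A_\ell,A'_\ell$.
So we still have a layering. The claim on the total weight is clear.

In a given round let $\xi_\ell=1$ if layer $\ell$ is active and fails, and let $\xi_\ell=7/8$ otherwise.
We maintain numbers $z_0,\ldots,z_b$, where $z_0=0$ always. For $\ell \geq 1$ we start with
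$z_\ell=R\Theta$, and in each round we update simultaneously
$$
z_\ell \gets \xi_\ell z_\ell+2z_{\ell-1} \ .
$$
We claim that $w(A_\ell) \leq \max\{\Theta,z_\ell\}$ holds throughout.
By induction, the set that layer $\ell$ keeps or finds has weight at most $\max\{\Theta,\xi_\ell z_\ell\}$.
If it also receives $A_{\ell-1}$, then layer $\ell-1$ was active, so $\Theta<w(A_{\ell-1}) \leq z_{\ell-1}$.
Its new weight is then at most $\Theta+\xi_\ell z_\ell+z_{\ell-1} \leq \xi_\ell z_\ell+2z_{\ell-1}$.
This proves the claim.

Let $\Phi=\sum_{\ell=1}^b 64^{-\ell}z_\ell$. Initially $\Phi \leq R\Theta/63$.
The conditional expectation of each $\xi_\ell$ is at most $15/16$,
so a round multiplies the expectation of $\Phi$ by at most $15/16+2/64=31/32$.
If some layer has weight above $\Theta$, then $\Phi>64^{-b}\Theta$.
By Markov's inequality, after $M$ rounds this has probability at most $64^bRe^{-M/32}/63<1/2$.
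\qed
\end{proof}

The lemma needs no independence between the layers, so they may all use the same sample.

\section{Proof of Theorem~\ref{t:star}} \label{s:star}

We first show how to shrink one star, in the setting of Section~\ref{s:tools}.

\begin{lemma} \label{l:star}
Let $Z$ be a star of size $N \geq 1$ with $\FF^Z=\emptyset$, and let $S$ be a sample of rate
$\alpha \geq 10/\kappa$ from $\DD=\EE \setminus H$.
We can find a link set $J'$ and a star $Z'$ such that $\FF^{J' \cup Z' \cup E(S)}=\emptyset$ and
$c(J') \leq 32\sigma(\DD)$, and such that $|Z'| \leq 7N/8$ with probability at least $1/2$.
\end{lemma}
\begin{proof}
By Lemma~\ref{l:trans}, $\FF$ has at most $N$ cores.
Run the growth process without free links, and stop as soon as at most $N/2$ cores are not $\DD$-rich.
Let $t^*$ be the stopping time. The run does not depend on $S$.

At any time $t<t^*$, more than $N/2$ cores are not $\DD$-rich.
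By Lemma~\ref{l:open}, the open hyperedges have mass at least $\kappa$ along the whole of their chains.
So Lemma~\ref{l:chain}(ii) gives $tN/2 \leq 8\sigma(\DD)$, and hence $t^*N \leq 16\sigma(\DD)$.

Let $Z'$ be the star that Lemma~\ref{l:trans} gives for $\FF^{J \cup E(S)}$, and prune against $Z' \cup E(S)$.
By Lemma~\ref{l:prune}, $c(J') \leq 2Nt^* \leq 32\sigma(\DD)$.

Suppose that when we stop there are $\nu \leq N$ cores, of which $p \leq N/2$ are not rich.
Let $\mu$ be the number of rich cores that have no far hyperedge in $S$.
Its expectation is at most $e^{-5/2}N<N/8$, so $\mu \leq N/4$ with probability at least $1/2$.
In that case Lemma~\ref{l:far}(ii) gives $|Z'| \leq \nu-(\nu-p-\mu)/2 \leq 7N/8$.
\qed
\end{proof}

We now prove the theorem. Start with $A_0=\emptyset$, and let each of the $b$ layers be a separate star
with one edge to every node of $V$. This is a layering. Give every star edge weight $1$,
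and let $\Theta=1/2$ and $R=2n$. Then $M=O(L)$ in Lemma~\ref{l:pipe}.

In each round draw one sample $S$ of rate $20/K$ from $\EE \setminus H$.
Every active layer $\ell$ applies Lemma~\ref{l:star} with this $S$ and with
$$
A=A_0 \cup \cdots \cup A_{\ell-1}, \ \ \ \ \kappa=K-\ell+1 \geq K/2, \ \ \ \ Z=A_\ell \ ,
$$
and proposes $A'_\ell=Z'$. Then we buy $S$, and add all the sets $J'$ to $A_0$.

By Lemma~\ref{l:pipe}, with probability at least $1/2$ all layers are empty after $M$ rounds.
In that case $B=A_0$ has $\df(B) \leq K-b$.
Otherwise we start again from the initial layering, keeping what we have bought.
The expected number of attempts is at most $2$, and each attempt has expected cost at most
$20M\tau/K=O(L\tau/K)$.

It remains to bound $c(A_0)$. Let $\epsilon=1$ if $K \geq L^2$, and let $\epsilon=1/L$ otherwise.
Then $x_h \leq \epsilon$ for all $h \notin H$, and $b\epsilon/K \leq 1/L$.
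The only links in $A$ are those of $A_0$, so $\sigma(\EE \setminus H) \leq 2(\tau+\epsilon\, c(A_0))/K$.
Hence a round increases $c(A_0)$ by at most $64b\tau/K+64c(A_0)/L$. After $M=O(L)$ rounds,
$$
c(A_0) \leq M \cdot \frac{64b\tau}{K} \cdot \Big(1+\frac{64}{L}\Big)^M=O(L^2\tau/K) \ .
$$

\section{Proof of Theorem~\ref{t:links}} \label{s:links}

The following lemma, again in the setting of Section~\ref{s:tools}, says that a sample makes an
expensive link cover cheaper by a constant factor. A sampled hyperedge with $A_h=\emptyset$ makes
all the cores that it meets equivalent. This may fail when $A_h \neq \emptyset$,
so such hyperedges get additional samples of their own.

\begin{lemma} \label{l:links}
Let $\DD=\{h \notin H:A_h \neq \emptyset\}$.
Let $B$ be a link set of cost $W>0$ with $\FF^B=\emptyset$, and let $S$ be a sample of rate
$\alpha \geq 10/\kappa$ from $\EE \setminus H$.
We can find $S' \subseteq \DD$ and a link set $B'$ such that $\FF^{B' \cup E(S \cup S')}=\emptyset$ and
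$$
\mathbb{E}[c(S')]=O(L\sigma(\DD)) \ , \ \ \ \ \ \
\mathbb{E}[c(B')] \leq W/4+O(L\sigma(\DD)+\alpha\tau) \ .
$$
\end{lemma}
\begin{proof}
Let $\eta=1/40$. Start with $S'=\emptyset$, and run the growth process until $\FF^J=\emptyset$,
with the following rule. Whenever more than an $\eta$ fraction of the cores are $\DD$-rich,
stop the clock, draw a fresh sample of rate $10/\kappa$ from $\DD$, add it to $S'$,
and add its new links to $J$ as free links. Repeat this while the condition holds.
The run does not depend on $S$. At the end, obtain $B'$ by pruning against $Q=E(S \cup S')$.

Each such sample contains a far hyperedge of a given rich core with probability above $1/2$.
By Lemma~\ref{l:far}(ii), it multiplies the expected number of cores by at most $1-\eta/4$.
So more than $j$ samples are drawn with probability at most $n(1-\eta/4)^j$,
and their expected number is $O(L)$. Each has expected cost at most $10\sigma(\DD)$.
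This gives the bound on $c(S')$.

To bound $c(B')$, fix the run. Every core is covered by a new link of $B$, and loads do not exceed costs. Thus
\begin{equation} \label{e:dual}
\int_0^\infty \nu(t)\,dt=\sum_C y_C \leq W \ ,
\end{equation}
and in particular the run ends by time $W$. Let $t_i=(1+\eta)^i\eta W/n$ and $\nu_i=\nu(t_i)$ for $i \geq 0$.
Call $[t_i,t_{i+1})$ {\em window} $i$. Its length is $\eta t_i$, and only $O(L)$ windows start before time $W$.
For window $i$, choose one chain for each core of $\CC(t_{i+2})$.
For $t$ in this window, a core of $\CC(t)$ {\em survives} if it lies on one of these chains.

Consider the pairs $(t,C)$ with $C \in \CC(t)$. The {\em measure} of a set of pairs is the integral
over $t$ of the number of its cores at time $t$. Give each pair the first of the following types that applies.
\begin{enumerate}
\item
$t<t_0$. These pairs have measure at most $nt_0=\eta W$.
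\item
$C$ does not survive. These pairs have measure at most
$$
\sum_{i \geq 0} \eta t_i(\nu_i-\nu_{i+2}) \leq 2\eta\sum_{i \geq 0} t_i(\nu_i-\nu_{i+1})
\leq 2\eta\int_0^\infty \nu(t)\,dt \leq 2\eta W \ .
$$
\item
The chain of $C$ ends in a $\DD$-rich core. By our rule, at a time $t$ in window $i$ there are at most
$\eta\nu_{i+2} \leq \eta\nu(t)$ such cores. By (\ref{e:dual}), the measure is at most $\eta W$.
\item
The hyperedges of $\DD$ that are open for $C$ have mass at least $\kappa/2$.
By Lemma~\ref{l:chain}(ii), the measure is at most $8\sigma(\DD)$ in each window,
and $O(L\sigma(\DD))$ in total.
\item
No $h \in S$ with $A_h=\emptyset$ is open for $C$. If a pair is not of types 1--4, then by
Lemma~\ref{l:open} its open hyperedges with $A_h=\emptyset$ have mass above $\kappa/2$.
The sample $S$ misses them with probability at most $e^{-5}<\eta$.
So the expected measure is at most $\eta W$.
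\item
All the remaining pairs.
\end{enumerate}

Let $h \in S$ with $A_h=\emptyset$ be open for two cores of $\CC(t)$. Then these cores are equivalent.
Indeed, a member of $\FF^{J_t}$ that contains exactly one of them is disjoint from the other,
so $h$ is open for it, and a new link in $Q$ covers it.
Hence the cores of type 6 at time $t$ lie in at most as many classes as there are
hyperedges $h \in S$ with $A_h=\emptyset$ that are open for a surviving core at time $t$.

We claim that a hyperedge $h$ with $A_h=\emptyset$ is open for some surviving core for a total time of
at most $2c_h(1+1/\eta)$. The windows $i$ with $\eta t_{i+1} \leq 2c_h$ lie within $[0,2c_h/\eta]$.
In the other windows, let $t$ be the first time at which $h$ is open for a surviving core,
and let $i$ be its window. The chain of that core continues until $t_{i+2}>t+2c_h$.
Since $A_h=\emptyset$, the hyperedge $h$ stays open for the chain until the current core contains $h$.
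By Lemma~\ref{l:chain}(i), this happens by time $t+2c_h$.
Every later core contains that core or is disjoint from it, so $h$ is never open again.
This proves the claim.

Count every core of types 1--5 as a separate class. By Lemma~\ref{l:prune},
$$
\mathbb{E}[c(B')] \leq 2\Big(5\eta W+O(L\sigma(\DD))+2(1+1/\eta)\,\mathbb{E}[c(S)]\Big) \ .
$$
The lemma follows, since $10\eta=1/4$ and $\mathbb{E}[c(S)] \leq \alpha\tau$.
\qed
\end{proof}

We now prove the theorem. Start with the layering in which $A_1=B$ and all the other sets are empty.
The set $A_0$ stays empty. The weight of a link is its cost, and $\Theta=\theta\tau/K$ for an absolute
constant $\theta \geq 1$ chosen below. Let $M=\lceil 32(5b+\ln R) \rceil$.

In each round draw one sample $S$ of rate $20/K$ from $\EE \setminus H$.
Every active layer $\ell$ applies Lemma~\ref{l:links} with this $S$, with
$A=A_1 \cup \cdots \cup A_{\ell-1}$ and $\kappa=K-\ell+1 \geq K/2$, and with $A_\ell$ in the role of $B$.
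It proposes $A'_\ell=B'$. Then we buy $S$ and all the sets $S'$.

We claim that in all these applications, during the first $M$ rounds,
\begin{equation} \label{e:small}
L\sigma(\DD) \leq \frac{\tau}{bK} \ .
\end{equation}
If $b=1$ then $A=\emptyset$, so $\DD=\emptyset$. Otherwise, Lemma~\ref{l:pipe} gives
$c(A) \leq 2^MR\tau/K$. As $x \leq 1$, we have $\sigma(\DD) \leq c(A)/\kappa \leq 2c(A)/K$.
So (\ref{e:small}) holds if $K \geq 2bL \cdot 2^MR$.
This follows from $K \geq L(2^bR)^\gamma$, with $\gamma=200$.

By (\ref{e:small}), an active layer has $\mathbb{E}[c(A'_\ell)] \leq c(A_\ell)/4+O(\tau/K)$,
where the hidden constant does not depend on $\theta$.
Choose $\theta$ so large that this is at most $\frac{7}{16}c(A_\ell)$ whenever $c(A_\ell)>\Theta$.
By Markov's inequality, the layer succeeds with probability at least $1/2$.
Also by (\ref{e:small}), the hyperedges bought in a round have expected cost $O(\tau/K)$.

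By Lemma~\ref{l:pipe}, with probability at least $1/2$ every layer has cost at most $\Theta$ after $M$ rounds.
If not, we start again from the initial layering, keeping what we have bought.
The expected cost of all the attempts is $O(M\tau/K)$.
Finally we buy every hyperedge that has a link in some layer.
This costs at most $b\Theta$, and gives $\df(\emptyset) \leq K-b$.

\section{Proof of Theorems \ref{t:node} and \ref{t:hyp}} \label{s:main}

\begin{proposition} \label{p:stage}
There is a number $K_0=L^{O(1)}$ with the following property.
Let $\df(\emptyset) \leq K$ for an integer $K \geq 1$, and let $b=\min\{\lceil K/2 \rceil,L\}$.
We can achieve $\df(\emptyset) \leq K-b$ at expected cost:
\begin{itemize}
\item[{\em (i)}]
$O(b\tau/K)$, if $K \geq K_0$.
\item[{\em (ii)}]
$O((L+b\ln L)\tau/K)$, if $x_h \leq 1/L$ for all $h \notin H$.
\end{itemize}
\end{proposition}
\begin{proof}
Let $R=\Theta(L^2)$ be such that $R \geq L^2$ and Theorem~\ref{t:star} guarantees $c(B) \leq R\tau/K$.
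Let $b'=\lceil \ln L \rceil$ and $K_0=2L(2^{b'}R)^\gamma$.
In both cases Theorem~\ref{t:star} applies, and gives $B$ at expected cost $O(L\tau/K)$.
We then apply Theorem~\ref{t:links} repeatedly, always with the same $B$.
At the start of each application, the current bound $K'$ on $\df(\emptyset)$ lies between $K/2$ and $K$.

For (ii), lower the bound by one, $b$ times. Each time we pay $O(\ln L \cdot \tau/K)$.
For (i), note that $b=L$ and $K' \geq L(2^{b'}R)^\gamma$.
So we may lower the bound by $b'$ at a time, with a smaller last step if needed.
There are $\lceil L/b' \rceil$ applications, each of expected cost $O(b'\tau/K)$.
\qed
\end{proof}

We call one application of Proposition~\ref{p:stage} a {\em stage}.

\paragraph{Proof of Theorem~\ref{t:hyp}.}
Let $x$ be an optimal solution of the cut LP, and let $\tau$ be its value.
Buy every $h$ with $x_h>1/L$. This costs at most $L\tau$.

Next we reduce the deficiency to at most $4n$. Buy a sample of rate $2$ from $\EE \setminus H$.
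If a set $X \subseteq V$ had $f(X)-d_H(X)=\rho>4n$, then the expected number of sampled hyperedges that
cover it is at least $2\rho$. By the Chernoff bound, this number is below $\rho$ with probability at most
$e^{-\rho/4} \leq e^{-n}$. There are $2^n$ sets, so we reach $\df(\emptyset) \leq 4n$ with probability
at least $1-2/e$. We repeat until this happens, at expected cost $O(\tau)$.

Now run stages, from $K=4n$ until $K=0$. Use (i) while $K \geq K_0$, and (ii) afterwards.
A stage has $b/K \leq \sum_{j=K-b+1}^K 1/j$. So the ratios $b/K$ sum to $O(L)$ over all the stages,
and to $O(\ln K_0)=O(\ln L)$ over the stages with $K<K_0$.
The term $L/K$ in (ii) equals $b/K$ if $b=L$. Each of the other stages at least halves $K$,
so their terms $L/K$ sum to at most $2L$. The expected total cost is therefore
$$
O(L+\ln^2 L) \cdot \tau=O(\tau\ln n) \ .
$$

For the second ratio, start with $H=\emptyset$ and take $K=k,k-1,\ldots,1$.
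For each $K$, run the growth process with $A=\emptyset$ and $\kappa=K$ to its end,
and prune against $\emptyset$ to get $B$. By Lemma~\ref{l:open}, the sum of $y_C$ over the cores
for which $h$ is open is at most the total load of the links of $h$, hence at most $\Delta c_h$.
By the same lemma, it follows that $K\sum_C y_C \leq \Delta\tau$.
So Lemma~\ref{l:prune} gives $c(B) \leq 2\Delta\tau/K$.
Theorem~\ref{t:links} with $b=1$ now gives $\df(\emptyset) \leq K-1$ at expected cost $O(\ln(2\Delta)\tau/K)$.
Summing over $K$ completes the proof.
\qed

\paragraph{Proof of Theorem~\ref{t:node}.}
The first ratio follows from Lemma~\ref{l:red} and Theorem~\ref{t:hyp}.
For the second, consider the hypergraph of Lemma~\ref{l:red},
and let $\opt$ be the cost of an optimal subgraph $G^*$ of the original instance.

Suppose that $\df(\emptyset) \leq K$, where $K \geq 1$. We claim that $H$ can be completed to a feasible
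solution at cost at most $K \cdot \opt$. Add the edges of $G^*$. For every non-terminal of $G^*$
add $K$ of its unbought copies, or all of them if fewer remain.
If a set $X$ is covered by the copies of a node that received $K$ new copies, then its requirement is met.
Otherwise we own every edge of $G^*$, and every copy of a node of $G^*$, that covers $X$.
So again its requirement is met.

Run stages from $K=k$ while $K \geq K_0$. Before each stage, solve the cut LP with the costs of $H$
set to zero. By the claim, its value is $\tau \leq K \cdot \opt$.
So by Proposition~\ref{p:stage}(i) the stage has expected cost $O(b \cdot \opt)$,
and these stages together have expected cost $O(k \cdot \opt)$.
Finally, apply Theorem~\ref{t:hyp} with the costs of $H$ set to zero.
This adds $O(LK_0 \cdot \opt)=L^{O(1)} \cdot \opt$.
\qed

\paragraph{Proof of Corollary~\ref{c:node}.}
Element-connectivity has $q^*=1$, so the first two ratios are cases of Theorem~\ref{t:node}.
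For node-connectivity we use the reduction of Chuzhoy and Khanna \cite{CK}.
It randomly chooses $O(k^3\ln n)$ sets $T_i$ of terminals. Instance $i$ keeps the requirements
inside $T_i$, and gives capacity $k$ to the nodes of $T_i$ and capacity $1$ to all the other nodes.
Every solution of the original instance is feasible for each instance $i$.
With high probability, any union of feasible solutions, one for each instance,
is feasible for the original instance. The nodes of $T_i$ have cost zero, so every instance has $q^*=1$.
We solve each of them within ratio $O(\ln n)$ and take the union, repeating if it is infeasible.
\qed

\end{document}
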